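\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\theoremstyle{remark}
\newtheorem{remarks}[lemmas]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Ascr}{\mathcal{A}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cont}{\mathbin{\lrcorner}}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\keywords{Derived categories, Hochschild cohomology, formality, Hodge numbers}
\title{The Hodge number $h^{0,2}$ is a derived invariant}
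\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth projective complex varieties with equivalent derived
categories have the same number of holomorphic two-forms, whatever their
dimension. Moreover, an algebraic correspondence identifies the transcendental
parts of their second cohomology groups.

An appendix establishes the derived invariance of all Hodge numbers in dimension
four, and in dimension five when the canonical or anticanonical bundle is
semiample.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field $k$ is a subfield of $\CC$, and varieties are smooth, projective
and geometrically connected. Our purpose is to recover part of the Hodge
decomposition of a variety $X$ from its derived category $D^b(X)$.

The global formality theorems of Calaque and Van den Bergh \cite{CV1,CV2}, which
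carry out a proposal of Kontsevich \cite{Ko}, compare Hochschild cochains with
poly-vector fields. Together with their counterpart for chains \cite{CRV}, they
identify the action of Hochschild cohomology on Hochschild homology with the
contraction action of $\bigoplus H^q(X,\wedge^pT_X)$ on
$\bigoplus H^q(X,\Omega^p_X)$. The first action depends only on $D^b(X)$ and has a
single grading. The second is bigraded, and derived equivalences do not respect the
bigrading. Nevertheless it is conjectured that the Hodge numbers $h^{p,q}(X)$
depend only on $D^b(X)$. This would follow from Orlov's conjecture that derived
equivalent varieties have isomorphic rational Chow motives \cite{Or}.

Hochschild homology gives only the sums $\sum_{p-q=r}h^{p,q}$. Popa and Schnell
\cite{PS} proved that $h^{0,1}$ is a derived invariant, using groups of
autoequivalences, and deduced the conjecture on Hodge numbers for threefolds (see
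also \cite{ACV}). Abuaf \cite{Ab} proved that the algebra $H^\ast(X,\Oscr_X)$ is a
derived invariant in dimension at most four. In higher dimension there are results
for special classes, such as varieties of maximal Albanese dimension \cite{CP} and
hyperk\"ahler varieties \cite{HN,Ta}. In positive characteristic the conjecture is
false \cite{AB}. To our knowledge the invariance of $h^{0,2}$ has been open in
every dimension greater than four.

Call $X$ and $Y$ \emph{derived equivalent} if there is a $k$-linear exact
equivalence $D^b(X)\to D^b(Y)$. They then have the same dimension, which we denote
by $n$. Cohomology, N\'eron--Severi groups and Brauer groups are those of the
associated complex varieties. We prove the following.

\begin{theorem}\label{main}
Let $X$ and $Y$ be derived equivalent.
\begin{enumerate}
\item We have $h^{0,2}(X)=h^{0,2}(Y)$.
\item There is a cycle $\zeta\in\CH^n(X\times Y)_\QQ$ which induces a morphism of
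graded algebras $H^\ast(X,\Oscr_X)\to H^\ast(Y,\Oscr_Y)$. This morphism restricts to
an isomorphism between the subalgebras generated in degrees one and two.
\item The same cycle induces isomorphisms of Hodge structures
\[
H^1(X,\QQ)\cong H^1(Y,\QQ),\qquad
H^2(X,\QQ)/\NS(X)_\QQ\cong H^2(Y,\QQ)/\NS(Y)_\QQ .
\]
\end{enumerate}
\end{theorem}

The cycle $\zeta$ is explicit. It depends on the equivalence, on an ample line
bundle on $Y$, and on an integer, of which finitely many values must be avoided.

\begin{corollary}\label{cor}
Let $X$ and $Y$ be derived equivalent.
\begin{enumerate}
\item The maximal divisible subgroups of their Brauer groups are isomorphic.
\item The largest rank of a holomorphic two-form is the same on $X$ and on $Y$.
\item If some product of holomorphic one-forms and two-forms on $X$ is a non-zero
$n$-form, then $H^\ast(X,\Oscr_X)\cong H^\ast(Y,\Oscr_Y)$ as graded algebras.
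\end{enumerate}
\end{corollary}

The Brauer group itself is not a derived invariant \cite{Ad}. Part (3) applies to
varieties of maximal Albanese dimension, where the equality of dimensions is due to
\cite{CP}, and to varieties with a generically non-degenerate two-form.

The proof rests on one observation. The operators of cup product with classes in
$H^2(X,\Oscr_X)$ commute with their complex conjugates, and this property survives
a derived equivalence. We show that $h^{0,2}$ is the \emph{largest} dimension of a
space of operators with this property coming from the second Hochschild cohomology
group. The same argument in degree one reproves the invariance of $h^{0,1}$.

Two ingredients come from earlier work. Abuaf \cite{Ab} compares the algebras
$H^\ast(\Oscr)$ after twisting the equivalence by line bundles. His comparison
needs a line bundle whose transform has non-zero rank, and we do not need one. The
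use of contraction operators to transport Hodge-theoretic information along an
equivalence is due to Taelman \cite{Ta}, for holomorphic symplectic varieties.

\medskip

In Appendix \ref{app} we combine Theorem \ref{main} with a signature computation
and obtain the following.

\begin{theorem}\label{low}
Let $X$ and $Y$ be derived equivalent.
\begin{enumerate}
\item If $n\le 4$ then $X$ and $Y$ have the same Hodge numbers. In each degree their
rational Hodge structures are isomorphic, and so are their $\ell$-adic Galois
representations.
\item If $n=5$ then $h^{p,q}(X)=h^{p,q}(Y)$ for $p\neq q$. The remaining Hodge
numbers agree if and only if the Picard numbers agree. This is the case when
$\omega_X$ or $\omega_X^{-1}$ is semiample, for example when $X$ is Calabi--Yau.
\end{enumerate}
\end{theorem}

We do not prove the conjecture on Hodge numbers in general. Remark \ref{three}
shows that our argument does not extend as it stands to $h^{0,3}$.

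\section{Notations and conventions}

We put $H(X)=H^\ast(X,\CC)=\bigoplus H^{p,q}(X)$ and identify this algebra with
$\bigoplus H^q(X,\Omega_X^p)$. The identification is normalized by powers of
$2\pi\sqrt{-1}$ so that Chern classes correspond.

An operator on $H(X)$ has \emph{bidegree} $(r,s)$ if it maps $H^{p,q}$ to
$H^{p+r,q+s}$. Its \emph{degree} is then $r+s$. Commutators and derivations are
graded by the parity of the degree. The conjugate of an operator $a$ is defined by
$\bar a(x)=\overline{a(\bar x)}$. A cohomology class is often identified with the
operator of left multiplication by it.

On $Y$ we fix an ample line bundle $\Oscr_Y(1)$. Its first Chern class is $\eta$,
and $L$ is multiplication by $\eta$.

\section{Preliminaries on Hodge theory}

\subsection{The Lefschetz decomposition}\label{lef}

We recall two classical facts \cite[Chapter 6]{Vo}. For $i\le n$ the map
$L^{n-i}\colon H^i(Y)\to H^{2n-i}(Y)$ is bijective, and $H(Y)$ is the direct sum of
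the spaces $L^jP^i$, where $P^i=H^i(Y)\cap\ker L^{n-i+1}$. Let $C$ act on $H^{p,q}$
by $(\sqrt{-1})^{p-q}$. The Hodge--Riemann relations say that
\begin{equation}\label{HR}
(x,y)=(-1)^{i(i-1)/2}\int_Y C(x)\,\bar y\,\eta^{n-i}
\end{equation}
is a positive definite Hermitian form on $P^i$. Note that $H^{i,0}\subset P^i$.

\begin{lemmas}\label{negative}
An operator of negative degree which commutes with $L$ is zero.
\end{lemmas}

\begin{proof}
Let $a$ be such an operator and $x\in P^i$. Then $L^{n-i+1}a(x)=0$. Since $a(x)$
has degree less than $i$, this forces $a(x)=0$. Hence $a$ vanishes on every
$L^jP^i$.
\end{proof}

\subsection{Derivations of the cohomology algebra}

\begin{lemmas}\label{der}
Let $q\ge1$ and let $\xi$ be a derivation of $H(Y)$ of bidegree $(-1,q-1)$. Put
$\alpha=\xi(\eta)\in H^{0,q}(Y)$.
\begin{enumerate}
\item If $\xi(\bar\alpha)=0$ then $\alpha=0$.
\item If $q=2$, $\alpha=0$ and $[\xi,\bar\xi]=0$, then $\xi=0$.
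\end{enumerate}
\end{lemmas}

\begin{proof}
(1) We may assume $q\le n$. The class $\bar\alpha\,\eta^{n-q+1}$ has holomorphic
degree $n+1$, so it is zero. Applying $\xi$ and using $\xi(\bar\alpha)=0$ we find
\[
(n-q+1)\,\bar\alpha\,\alpha\,\eta^{n-q}=0.
\]
By the positivity of \eqref{HR} it follows that $\alpha=0$.

(2) Now $\xi$ has degree zero and commutes with $L$. So $\xi$ and $\bar\xi$
preserve each $P^i$. For reasons of bidegree $\xi$ kills $H^{2n}(Y)$. Hence for
$x,y\in P^i$ we have
\[
\int_Y\xi(x)\,y\,\eta^{n-i}=-\int_Y x\,\xi(y)\,\eta^{n-i}.
\]
Furthermore $C\xi=-\xi C$, because $\xi$ lowers $p-q$ by two. These two identities
give $(\xi x,y)=(x,\bar\xi y)$. In other words $\bar\xi$ is the adjoint of $\xi$
for the form \eqref{HR}. By hypothesis $\xi$ is then a normal operator on $P^i$. It
is also nilpotent, so it vanishes on $P^i$. As it commutes with $L$, it vanishes on
$H(Y)$.
\end{proof}

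\section{Preliminaries on Hochschild structures}

\subsection{Contraction operators}\label{contraction}

Consider the graded commutative algebra
\[
\HT^\ast(X)=\bigoplus_q \HT^q(X),\qquad
\HT^q(X)=\bigoplus_{p=0}^q H^{q-p}(X,\wedge^pT_X).
\]
It acts on $H(X)$ by contraction, written $a\cont x$. Let
$\Ascr^q(X)\subset\End H(X)$ be the image of $\HT^q(X)$, and let $\Ascr^q_p(X)$ be
the image of $H^{q-p}(X,\wedge^pT_X)$. The operators in $\Ascr^q_p(X)$ have bidegree
$(-p,q-p)$. Therefore
\[
\Ascr^q(X)=\Ascr^q_0(X)\oplus\dots\oplus\Ascr^q_q(X).
\]
We need two properties of these spaces, both immediate from the definition.
\begin{enumerate}
\item[(C1)] $\Ascr^q_0(X)$ consists of the multiplications by classes in $H^{0,q}(X)$.
\item[(C2)] The elements of $\Ascr^q_1(X)$ are derivations of $H(X)$.
\end{enumerate}
The map $a\mapsto a\cont1$ is the projection $\HT^\ast(X)\to H^\ast(X,\Oscr_X)$,
which is a morphism of algebras.

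\subsection{Fourier--Mukai transforms}\label{FM}

Let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence. By Orlov's theorem it is given
by a kernel $\Pscr\in D^b(X\times Y)$. Put $v(\Pscr)=\ch(\Pscr)\sqrt{\td(X\times Y)}$
and
\[
\Phi^H\colon H(X)\to H(Y)\colon\quad x\mapsto p_{Y\ast}\bigl(v(\Pscr)\,p_X^\ast x\bigr).
\]
This construction is compatible with composition. So $\Phi^H$ is bijective, and its
inverse is also given by an algebraic class. The map $\Phi^H$ preserves parity and
rational cohomology, and it preserves $\bigoplus_{p-q=r}H^{p,q}$ for each $r$. See
\cite[Chapter 5]{Hu} for all this.

Formality enters through the following known theorem.

\begin{theorems}[\cite{Ca,CV2,CRV,MS}]\label{formality}
There is an isomorphism of graded algebras $\Phi^{\HT}\colon\HT^\ast(X)\to\HT^\ast(Y)$
such that
\[
\Phi^H(a\cont x)=\Phi^{\HT}(a)\cont\Phi^H(x)
\]
for all $a\in\HT^\ast(X)$ and $x\in H(X)$.
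\end{theorems}

The statement is assembled as follows, as in \cite{Ta}. An equivalence induces an
isomorphism of Hochschild cohomology algebras and a compatible isomorphism of
Hochschild homology modules \cite[Theorem 8.1]{Ca}. The
Hochschild--Kostant--Rosenberg maps, corrected by the square root of the Todd class,
turn the algebra into $\HT^\ast$ \cite{CV2} and the module into $H$ with its
contraction action \cite{CRV}. They turn the map on Hochschild homology into $\Phi^H$
\cite[Theorem 1.2]{MS}.

In particular
\begin{equation}\label{transport}
\Phi^H\circ\Ascr^q(X)\circ(\Phi^H)^{-1}=\Ascr^q(Y).
\end{equation}
The individual summands $\Ascr^q_p$ are not preserved in general.

\begin{lemmas}\label{stable}
For all $t\in\CC$ we have $e^{-tL}\Ascr^q(Y)e^{tL}=\Ascr^q(Y)$. Moreover
$[L,\Ascr^q_p(Y)]\subset\Ascr^q_{p-1}(Y)$, where $\Ascr^q_{-1}(Y)=0$.
\end{lemmas}

\begin{proof}
Tensoring with $\Oscr_Y(m)$ acts on $H(Y)$ by $e^{mL}$. So the first claim holds for
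integral $t$ by \eqref{transport}. As $e^{tL}$ is polynomial in $t$, it holds for
all $t$. For the second claim, differentiate at $t=0$ and compare bidegrees.
\end{proof}

\section{Null subspaces}

\subsection{Definition}\label{nulldef}

We call a linear subspace $N\subset\Ascr^q(Y)$ \emph{null} if
\[
[a,\bar b]=0\qquad\text{for all }a,b\in N.
\]
The conjugate $\bar b$ need not lie in $\Ascr^q(Y)$. The commutator is taken in
$\End H(Y)$.

Since $H(Y)$ is graded commutative, $\Ascr^q_0(Y)$ is null by (C1). The null
condition is preserved under conjugation by any isomorphism which respects parity
and real cohomology. The null subspaces of a given dimension form a closed subset of
the Grassmannian of $\Ascr^q(Y)$ for the Euclidean topology.

\subsection{Null subspaces stable under the Lefschetz operator}

\begin{lemmas}\label{fixed}
Let $q\in\{1,2\}$. If $N\subset\Ascr^q(Y)$ is null and $[L,N]\subset N$, then
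$N\subset\Ascr^q_0(Y)$.
\end{lemmas}

\begin{proof}
Write $a\in N$ as $a_0+a_1+a_2$ with $a_p\in\Ascr^q_p(Y)$. If $q=1$ then $a_2=0$.

We first show that $a_2=0$ implies $a_1=0$. By (C2), $\xi=a_1$ is a derivation of
bidegree $(-1,q-1)$. Put $\alpha=\xi(\eta)$. By (C1), $a_0$ commutes with $L$, and so
\[
[L,a]=[L,\xi]=-\alpha .
\]
Hence multiplication by $\alpha$ belongs to $N$. Since $N$ is null, we obtain
\[
0=[a,\bar\alpha]=[\xi,\bar\alpha]=\xi(\bar\alpha).
\]
Lemma \ref{der}(1) gives $\alpha=0$, which means that $\xi$ commutes with $L$.

If $q=1$ then $\xi$ has degree $-1$, and it vanishes by Lemma \ref{negative}. If
$q=2$ then $\xi$ has degree zero and $a_0$ has degree two. The degree zero component
of the equation $[a,\bar a]=0$ is therefore $[\xi,\bar\xi]=0$. Now $\xi$ vanishes by
Lemma \ref{der}(2).

It remains to prove that $a_2=0$ when $q=2$. By Lemma \ref{stable} the element
$[L,a]\in N$ has no component in $\Ascr^2_2(Y)$, and its component in
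$\Ascr^2_1(Y)$ is $[L,a_2]$. The first part of the proof, applied to $[L,a]$, shows
that $[L,a_2]=0$. As $a_2$ has degree $-2$, it is zero by Lemma \ref{negative}.
\end{proof}

\subsection{Twisting}

\begin{propositions}\label{key}
Let $q\in\{1,2\}$ and let $N\subset\Ascr^q(Y)$ be null. For all but finitely many
$t\in\CC$ the linear map
\[
N\to H^{0,q}(Y)\colon\quad a\mapsto \bigl(e^{-tL}\,a\,e^{tL}\bigr)(1)
\]
is injective. In particular $h^{0,q}(Y)$ is the largest dimension of a null subspace
of $\Ascr^q(Y)$.
\end{propositions}

\begin{proof}
Put $N_t=e^{-tL}Ne^{tL}$. By Lemma \ref{stable}, $t\mapsto N_t$ is a morphism from
the affine line to the Grassmannian of $(\dim N)$-dimensional subspaces of
$\Ascr^q(Y)$. It extends to the projective line. Let $N_\infty$ be its value at
infinity.

We have $e^{-sL}N_te^{sL}=N_{s+t}$. Letting $t$ tend to infinity, we find that
$N_\infty$ is fixed under conjugation by every $e^{sL}$. Hence
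$[L,N_\infty]\subset N_\infty$. For real $t$ the operator $e^{tL}$ is real, so $N_t$
is null. Letting $t$ tend to infinity along the real axis, we find that $N_\infty$ is
null.

By Lemma \ref{fixed} we get $N_\infty\subset\Ascr^q_0(Y)$. Thus evaluation at $1$,
which maps $\Ascr^q(Y)$ to $H^{0,q}(Y)$, is injective on $N_\infty$. This is a
Zariski open condition on the Grassmannian, so it holds for all but finitely many of
the $N_t$. The last assertion follows because $\Ascr^q_0(Y)$ is null and has
dimension $h^{0,q}(Y)$.
\end{proof}

\begin{remarks}\label{three}
The injectivity fails for $q=3$. Let $Y$ be a Calabi--Yau threefold with volume form
$\Omega$, with $h^{1,0}=h^{2,0}=0$ and $h^{1,1}\ge2$. Choose a non-zero real class
$y\in H^{2,2}(Y)$ with $y\eta=0$, and let $a\in\Ascr^3_1(Y)$ satisfy $a(\Omega)=y$.
The only other summand of $H(Y)$ on which $a$ can be non-zero is $H^{1,1}$. For
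$x\in H^{1,1}$ we have $\Omega x=0$, whence
\[
a(x)=\frac{\int yx}{\int\Omega\bar\Omega}\;\bar\Omega .
\]
As $\int\Omega\bar\Omega$ is purely imaginary, this gives $a\bar a+\bar aa=0$. So
$\CC a$ is null, and yet $a(e^{t\eta})=0$ for all $t$.
\end{remarks}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

Let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence. For $q=1,2$ put
\[
N^q=\Phi^H\circ\Ascr^q_0(X)\circ(\Phi^H)^{-1}.
\]
By \eqref{transport} this is a subspace of $\Ascr^q(Y)$, and its dimension is
$h^{0,q}(X)$. Since $\Phi^H$ respects parity and real cohomology, $N^q$ is null. Now
Proposition \ref{key} yields $h^{0,q}(X)\le h^{0,q}(Y)$. Exchanging $X$ and $Y$ we
get equality. This proves (1).

Choose an integer $m$ such that the map in Proposition \ref{key} is injective at
$t=m$, both for $N^1$ and for $N^2$. We replace $\Phi$ by $\Oscr_Y(-m)\otimes\Phi(-)$,
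which replaces $\Phi^H$ by $e^{-mL}\Phi^H$. After this change, evaluation at $1$ is
injective on $N^1$ and on $N^2$. Consider the morphism of graded algebras
\[
\psi\colon H^\ast(X,\Oscr_X)\hookrightarrow\HT^\ast(X)
\xrightarrow{\Phi^{\HT}}\HT^\ast(Y)\twoheadrightarrow H^\ast(Y,\Oscr_Y).
\]
Put $u=(\Phi^H)^{-1}(1)$. By Theorem \ref{formality} we have
\begin{equation}\label{psi}
\psi(\alpha)=\Phi^{\HT}(\alpha)\cont1=\Phi^H(\alpha u).
\end{equation}
By the choice of $m$ the map $\psi$ is injective in degrees one and two. Comparing
dimensions, it is bijective in these degrees.

Let $B_X\subset H^\ast(X,\Oscr_X)$ be the subalgebra generated in degrees one and
two, and define $B_Y$ likewise. Then $\psi$ maps $B_X$ onto $B_Y$. By symmetry there
is also a surjection from $B_Y$ to $B_X$. Both spaces have finite dimension, so
$\psi\colon B_X\to B_Y$ is an isomorphism.

The class $u$ is represented by an element of $\CH^\ast(X)_\QQ$, namely the image of
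$1$ under the Mukai vector of the inverse kernel. Let $\zeta$ be the component of
codimension $n$ of $v(\Pscr)\,p_X^\ast u$. For $x\in H^i(X)$, the class $\zeta_\ast x$
is the component of degree $i$ of $\Phi^H(xu)$. If $x\in H^{0,i}(X)$ then
$\Phi^H(xu)$ already has degree $i$ by \eqref{psi}. Hence $\zeta_\ast$ induces
$\psi$. This proves (2).

For (3), observe that $\zeta_\ast$ is a morphism of rational Hodge structures in each
degree. It is bijective on $H^{0,1}$, so by conjugation it is bijective on $H^1$. By
the Lefschetz theorem on $(1,1)$-classes it induces a map
\[
H^2(X,\QQ)/\NS(X)_\QQ\to H^2(Y,\QQ)/\NS(Y)_\QQ .
\]
The same theorem, together with the semisimplicity of polarizable Hodge structures,
shows that neither side has a non-zero subquotient of pure type $(1,1)$. The kernel
and the cokernel are of this type, because the map is bijective on $H^{0,2}$. So both
vanish.\qed

\subsection{Proof of Corollary \ref{cor}}

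The Brauer group of a smooth projective complex variety is the direct sum of a finite
group and $(\QQ/\ZZ)^{b_2-\rho}$, where $\rho$ is the Picard number. So (1) follows
from Theorem \ref{main}(3).

A holomorphic two-form $\sigma$ has rank at least $2r$ at some point if and only if
$\sigma^r\ne0$. Complex conjugation identifies the algebra of holomorphic forms with
$H^\ast(\Oscr)$. So (2) follows from $B_X\cong B_Y$.

In (3) the hypothesis says that $B_X$ contains an element $\beta\neq0$ of degree $n$.
Then $\psi(\beta)\ne0$, so $\beta u\neq0$ by \eqref{psi}. Write $u=\sum u_p$ with
$u_p\in H^{p,p}(X)$. As $\beta u_p=0$ for $p>0$, the scalar $u_0$ is not zero. Hence
multiplication by $u$ is injective, and so is $\psi$. Since $B_Y\cong B_X$, the
hypothesis also holds for $Y$. Thus there is an injection in the other direction as
well, and $\psi$ is bijective.\qed

\appendix

\section{Varieties of small dimension}\label{app}

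\subsection{Introduction and statement of the result}

This appendix uses only the statement of Theorem \ref{main}. Its other main
ingredient is the signature of the Mukai pairing. That computation is elementary and
may well be known, although we have no reference for it.

We work in Andr\'e's category of motives over $k$ \cite[Th\'eor\`eme 0.4 and \S4]{An}.
It is a semisimple abelian category with Tate twists. It has a faithful exact
realization in polarizable rational Hodge structures, and realizations in $\ell$-adic
Galois representations. A variety $X$ has motives $\hh^i(X)$ realizing its cohomology
groups, and a cycle of codimension $n+j$ on $X\times Y$ induces morphisms
$\hh^i(X)\to\hh^{i+2j}(Y)(j)$. For the statements on Hodge structures one may simply
use the category of polarizable Hodge structures instead.

\begin{theorems}\label{motives}
Let $X$ and $Y$ be derived equivalent. Then $\hh^i(X)\cong\hh^i(Y)$ for all $i$ if
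$n\le4$, and for all odd $i$ if $n=5$.
\end{theorems}

For $n\le4$ this is the analogue of Orlov's conjecture for Andr\'e's motives. It
contains Theorem \ref{low}(1).

\subsection{The signature}

Fix a simple motive $V$, of weight $w$. For $i\equiv w\bmod 2$ let $m_i(X)$ be the
multiplicity in $\hh^i(X)$ of the Tate twist of $V$ which has weight $i$. By the hard
Lefschetz theorem $m_i(X)=m_{2n-i}(X)$.

\begin{propositions}\label{signature}
The number $\sum_im_i(X)$ is a derived invariant. If $w\equiv n\bmod2$ then so is
$\sum_{j\in\ZZ}(-1)^jm_{n+2j}(X)$.
\end{propositions}

\begin{proof}
Let $H_V(X)\subset H(X)$ be the complex realization of the sum of all simple summands
of the $\hh^i(X)$ which are Tate twists of $V$. Algebraic correspondences preserve
these subspaces. Hence $\Phi^H$ induces an isomorphism $H_V(X)\cong H_V(Y)$. Taking
dimensions gives the first claim.

For $x\in H^i(X)$ put $x^\vee=(\sqrt{-1})^ix$. The map $\Phi^H$ is an isometry for the
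Mukai pairing $\int x^\vee y\,e^{c_1/2}$ \cite[Proposition 5.44]{Hu}. An equivalence
commutes with Serre functors, so $\Phi^H$ intertwines the multiplications by
$e^{-c_1(X)}$ and $e^{-c_1(Y)}$. Taking logarithms, it intertwines those by $c_1(X)$
and $c_1(Y)$. Since $\Phi^H$ is also real, it preserves the sesquilinear form
\[
b(x,y)=\int x^\vee\,\bar y .
\]
For $x,y$ of the same parity $e$ one has $\overline{b(y,x)}=(-1)^{n+e}b(x,y)$.

Assume $w\equiv n\bmod 2$. After a twist we may suppose $w=n$. Choose $p,q$ with
$p+q=n$ and $d=\dim V^{p,q}\neq0$. Put
\[
W(Y)=\bigoplus_{j\in\ZZ}W_j,\qquad W_j=H_V(Y)\cap H^{p+j,q+j}(Y).
\]
Then $\dim W_j=d\,m_{n+2j}(Y)$. The form $b$ is Hermitian on $W(Y)$, and $\Phi^H$ is
an isometry from the similarly defined space $W(X)$ onto $W(Y)$.

Let us compute the signature. The form pairs $W_j$ only with $W_{-j}$, so the summands
$W_j\oplus W_{-j}$ with $j>0$ contribute zero. The Lefschetz decomposition respects
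$H_V(Y)$, and it gives an orthogonal decomposition
\[
W_0=\bigoplus_{j\ge0}L^j\bigl(W_{-j}\cap P^{n-2j}\bigr).
\]
The $j$-th summand has dimension $d\,(m_{n-2j}-m_{n-2j-2})$. By \eqref{HR} the form
$b$ is definite on it, of sign $\epsilon(-1)^j$, where $\epsilon=\pm1$ depends only on
$p$ and $q$. So the signature is
\[
\epsilon d\sum_{j\ge0}(-1)^j(m_{n-2j}-m_{n-2j-2})
=\epsilon d\sum_{j\in\ZZ}(-1)^jm_{n+2j}.
\]
The same computation applies to $X$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{motives}]
By semisimplicity it suffices to compare the numbers $m_i$ for every $V$ and for
$i\le n$. Clearly $m_0$ is invariant. So is $m_1$, because
$\zeta\colon\hh^1(X)\to\hh^1(Y)$ is an isomorphism by Theorem \ref{main}(3).

If $n\le3$, or if $n=4$ and $w$ is odd, there is at most one further unknown. It is
determined by $\sum m_i$. If $n=4$ and $w$ is even, Proposition \ref{signature} gives
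the two invariants $2m_0\pm2m_2+m_4$, and these determine $m_2$ and $m_4$. If $n=5$
and $w$ is odd, it gives $2m_1\pm2m_3+m_5$, and these determine $m_3$ and $m_5$.
\end{proof}

\subsection{A Chern number}

In this subsection we may assume $k=\CC$. We write $e$ for the topological Euler
characteristic. It is a derived invariant, since $\Phi^H$ preserves parity.

\begin{propositions}\label{chern}
Let $X$ and $Y$ be derived equivalent. If $\omega_X$ or $\omega_X^{-1}$ is semiample,
then $c_1c_{n-1}(X)=c_1c_{n-1}(Y)$.
\end{propositions}

\begin{proof}
Let $m\neq0$ be such that $\omega_X^m$ is globally generated. The equivalence induces
an isomorphism $H^0(X,\omega_X^m)\cong H^0(Y,\omega_Y^m)$, written $s\mapsto s'$,
which is compatible with the natural transformations $E\to E\otimes\omega^m$ defined by
sections \cite[\S6.1]{Hu}. An object $E$ is supported on the zero locus $Z(s)$ if and
only if a power of $s$ acts on it by zero. Hence $\Phi$ matches the objects supported
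on $Z(s)$ with those supported on $Z(s')$.

It follows that $\omega_Y^m$ is globally generated, since a base point would give a
non-zero object supported on every $Z(s')$. So for general $s$ both $Z(s)$ and $Z(s')$
are smooth. Passing to quotient categories, we find that the DG-categories of perfect
complexes on $X\setminus Z(s)$ and on $Y\setminus Z(s')$ are Morita equivalent. Their
periodic cyclic homology is the de Rham cohomology of these open sets, graded by
parity \cite{Ke,We}. Hence the two open sets have the same Euler characteristic, and
so $e(Z(s))=e(Z(s'))$.

By adjunction
\[
e(Z(s))=\int_X c(X)\,\frac{-mc_1(X)}{1-mc_1(X)} .
\]
The right hand side is a polynomial in $m$ with linear coefficient $-c_1c_{n-1}(X)$.
We have shown that it agrees with the corresponding polynomial for $Y$ at infinitely
many integers.
\end{proof}

\subsection{Proof of Theorem \ref{low}}

Only (2) remains, so let $n=5$. The numbers $h^{p,q}$ with $p+q$ odd are invariant by
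Theorem \ref{motives}. By Hodge symmetry and Serre duality, the invariant sums
$\sum_{p-q=r}h^{p,q}$ for $r=4,2,0$ are respectively
\[
2h^{4,0},\qquad 2h^{2,0}+2h^{3,1},\qquad 2+2h^{1,1}+2h^{2,2}.
\]
Together with Theorem \ref{main}(1), this shows that all $h^{p,q}$ with $p\neq q$ are
invariant, and that $h^{1,1}+h^{2,2}$ is invariant.

Put $\delta=h^{1,1}(Y)-h^{1,1}(X)$. All Hodge numbers agree if and only if $\delta=0$.
Since $b_2-\rho$ and $h^{2,0}$ are invariant by Theorem \ref{main}, we have
$\delta=\rho(Y)-\rho(X)$.

Finally, the identity of Libgober and Wood \cite{LW} reads
\[
\sum_{p,q}(-1)^{p+q}\binom p2h^{p,q}=\frac{n(3n-5)}{24}\,c_n+\frac1{12}\,c_1c_{n-1}.
\]
In passing from $X$ to $Y$, the numbers $h^{1,1},h^{2,2},h^{3,3},h^{4,4}$ change by
$\delta,-\delta,-\delta,\delta$. So the left hand side changes by
$(0-1-3+6)\delta=2\delta$, while $c_5=e$ does not change. We obtain
\[
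c_1c_4(Y)-c_1c_4(X)=24\,\delta .
\]
If $\omega_X$ or $\omega_X^{-1}$ is semiample, Proposition \ref{chern} now gives
$\delta=0$.\qed

\end{document}
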